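\documentclass{article}

\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cc}[1]{\mathsf{#1}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\io}{\mathrm{i.o.}\text{-}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\step}{\operatorname{step}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\vol}{\operatorname{vol}}

\title{Graph Non-Isomorphism Has Short Proofs with Short Advice:\\ No Nondeterministic Hardness Needed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Graph non-isomorphism has an Arthur--Merlin protocol. The known ways of turning it into a polynomial-size written proof either assume a lower bound against nondeterministic computation, or use advice at least as long as the input.

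We show that lower bounds against \emph{deterministic} circuits suffice, given a little advice. We obtain the following results for a class of problems that contains graph and tensor non-isomorphism, the collision problem, and the complement of $\cc{GapSVP}$ with factor $\sqrt{\ell/\log \ell}$ in dimension $\ell$.
\begin{enumerate}
    \item Under the standard assumption that $\cc{E}$ requires exponential-size circuits, these problems are in $\cc{NP}$ with $O(\log n)$ bits of advice.
    \item Unconditionally, they are in $\cc{MA}$ with $n^{\varepsilon}$ bits of advice, on infinitely many input lengths.
    \item The whole class has subexponential-size proofs with $n^{\varepsilon}$ bits of advice, infinitely often, if and only if $\cc{NEXP}\not\subset\cc{P}/\poly$.
\end{enumerate}
\end{abstract}

\section{Introduction}

Whether two non-isomorphic graphs always have a short proof of their non-isomorphism is a long-standing question in complexity theory. They do if the verifier may first issue a random challenge: the problem is in $\cc{AM}$ \cite{GMW91,GS86}. It is not known to be in $\cc{NP}$, or even in $\cc{MA}$, where the proof is written before the coins are tossed. Membership in $\cc{NP}$ is open already for groups given by their multiplication tables (see \cite{GKL26}). Babai's algorithm \cite{Bab16} gives proofs of quasipolynomial size for graphs, but nothing comparable is known for related problems such as tensor isomorphism.

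Lattice problems show a similar gap. In dimension $\ell$, approximating the length of a shortest vector within $\sqrt{\ell/\log \ell}$ is in $\cc{coAM}$ \cite{GG00}. Containment in $\cc{coNP}$ is known only for factors $\Omega(\sqrt{\ell})$ \cite{AR05,Gao26}.

One may hope to remove the challenge by derandomization. If $\cc{E}$ requires deterministic circuits of size $2^{\Omega(n)}$, then $\cc{BPP}=\cc{P}$ and $\cc{MA}=\cc{NP}$ \cite{IW97}. For $\cc{AM}$, a stronger assumption has been needed, because deciding whether Merlin can answer a challenge is itself an $\cc{NP}$ question. Arvind and K\"obler \cite{AK01}, Klivans and van Melkebeek \cite{KvM02}, Miltersen and Vinodchandran \cite{MV05}, and Shaltiel and Umans \cite{SU05} assume hardness against nondeterministic circuits or circuits with $\cc{SAT}$ gates. Gutfreund, Shaltiel and Ta-Shma \cite{GST03} assume hardness against Arthur--Merlin protocols. To our knowledge, no weaker kind of assumption was known to suffice for graph non-isomorphism. This leaves the question:
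\begin{center}
\emph{Does the assumption that derandomizes $\cc{BPP}$ also derandomize graph non-isomorphism?}
\end{center}
We show that it does, up to $O(\log n)$ bits of advice.

\paragraph{Short Advice} Advice is a trusted string that depends only on the input length. Every problem in $\cc{AM}$ is in $\cc{NP}/\poly$: amplify the protocol, and let the advice be one challenge that is sound for all $2^n$ inputs. This challenge has at least $n$ bits. In our proof systems \emph{Merlin} supplies the challenge, and the advice only helps Arthur check that it is sound.

\paragraph{The Range Avoidance Problem} In the problem $\cc{Avoid}$ \cite{KKMP21,Kor21}, one is given a circuit $C:\bits^m\to\bits^{m+1}$ and must find a \emph{non-image}, that is, a string outside $\Img(C)$. Je\v{r}\'abek \cite{Jer04} and Korten \cite{Kor21} showed how to obtain one from a hard truth table and an $\cc{NP}$ oracle. Algorithms for $\cc{Avoid}$ have since yielded near-maximum circuit lower bounds \cite{CHR24,Li24,CLL25,RW26}. We use non-images as challenges.

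\subsection{Our Results}

Our theorems apply to every promise problem with a \emph{samplable gap} (Definition~\ref{def:gap}). Informally, such a problem asks for a lower bound on the size of an $\cc{NP}$ set. On no-instances, some small circuit samples the set and gives every element more weight than the claimed size allows. This circuit only has to exist, and nobody needs to find it.

\subsubsection{Proofs from deterministic hardness}

\begin{theorem}\label{thm:high}
Suppose that for some $\delta>0$, some language in $\cc{E}$ (or even in $\cc{NE}$) requires deterministic circuits of size $2^{\delta d}$ at all large input lengths $d$. Then every problem with a samplable gap is in $\cc{NP}/O(\log n)$.
\end{theorem}

\subsubsection{Unconditional Merlin--Arthur proofs}

With more advice and a randomized verifier, no assumption is needed.

\begin{theorem}\label{thm:ma}
For every $\varepsilon>0$, every problem with a samplable gap is in $\io\cc{MA}/n^{\varepsilon}$.
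\end{theorem}

Hence any derandomization of promise-$\cc{BPP}$, whether or not it comes from a pseudorandom generator, carries over to these protocols.

\begin{corollary}\label{cor:bpp}
If $\cc{prBPP}=\cc{prP}$, then for every $\varepsilon>0$, every problem with a samplable gap is in $\io\cc{NP}/n^{\varepsilon}$.
\end{corollary}

\subsubsection{An equivalence with circuit lower bounds}

At the low end, deterministic hardness is also necessary. The next theorem extends the equivalence of Impagliazzo, Kabanets and Wigderson \cite{IKW02} from randomized algorithms to our class of Arthur--Merlin protocols.

\begin{theorem}\label{thm:low}
The following statements are equivalent.
\begin{enumerate}
    \item $\cc{NEXP}\not\subset\cc{P}/\poly$.
    \item For every $\varepsilon>0$, every problem with a samplable gap is in $\io\cc{NTIME}[2^{n^{\varepsilon}}]/n^{\varepsilon}$.
\end{enumerate}
\end{theorem}

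\subsubsection{Isomorphism, collision and lattice problems}

\begin{theorem}\label{thm:examples}
The following problems have a samplable gap.
\begin{enumerate}
    \item Non-isomorphism of graphs and of groups given by tables, and over finite fields, non-isomorphism of $3$-tensors and permutation inequivalence of linear codes.
    \item The collision problem: accept a circuit if it is injective, and reject it if every point of its image has at least two preimages.
    \item For every constant $c>0$, the complement of $\cc{GapSVP}$ with factor $c\sqrt{\ell/\log \ell}$ on full-rank lattices in $\mathbb{Z}^{\ell}$.
\end{enumerate}
\end{theorem}

Our results have three limitations. We do not remove the advice, so it remains open whether graph non-isomorphism is in $\cc{NP}$ under deterministic hardness alone. Theorem~\ref{thm:ma} holds only for infinitely many lengths. Finally, we do not cover all of $\cc{AM}$.

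\subsection{Proof Overview}

\subsubsection{A Cheating Prover Compresses the Challenge}

In the Goldwasser--Sipser protocol \cite{GS86}, Merlin shows that a set is large by finding elements that hash to targets chosen by Arthur. Take two rigid graphs on $\ell$ vertices, and consider the set of their relabelled copies. It has $2\cdot\ell!$ elements if the graphs are non-isomorphic. If they are isomorphic, it has $\ell!$ elements, each described by a permutation of the first graph.

A Merlin who cheats on many targets therefore gives descriptions of them that are too short. These descriptions can be decoded \emph{deterministically}. So there is one circuit $C$ for each input length such that every non-image of $C$ is a sound challenge for all inputs.

The observation that samples compress better in the isomorphic case is due to Allender, Grochow, van Melkebeek, Moore and Morgan \cite{AGMMM18}. They used it to reduce isomorphism problems to the Minimum KT Problem. We also use their method of encoding the outputs of a sampler by hashing.

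\subsubsection{Certifying a Non-Image}

Merlin must now prove that his challenge is a non-image, which is a $\cc{coNP}$ statement. As in \cite{Jer04,Kor21}, we compose $C$ with itself along the binary tree of Goldreich, Goldwasser and Micali \cite{GGM86}. A short string placed at a vertex then expands to a truth table on the leaves below it. Like Li \cite{Li24}, we represent a whole subtree by the string at its root and follow a single path, so the tree may have superpolynomial size.

We compare these tables with a hard function $f$. Define the value of a vertex to be the best agreement with $f$ that a string placed there can achieve. The value is $1$ at the leaves. It is noticeably smaller at the root, since a string at the root gives a small deterministic circuit. So somewhere along a path, omitting a single application of $C$ makes the value jump.

The advice names this place and a threshold inside the jump. Merlin sends a string whose agreement exceeds the threshold. It cannot begin with an output of $C$, since otherwise a shorter string would have the same agreement.

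\subsubsection{Removing the Assumption}

Arthur only has to estimate an agreement, so he needs few values of $f$. We take $f$ from a checkable $\cc{PSPACE}$-complete language, as in Santhanam's lower bound \cite{San09}. If the language has polynomial-size circuits, then $\cc{PSPACE}=\cc{MA}$ and we are done. Otherwise we use the first length at which it is too hard for the tree. At that length its circuits are still small enough for Merlin to send. Infinitely often this length, and with it the name of a vertex, is below $n^{\varepsilon}$.

\section{Preliminaries}

Logarithms are in base two. Circuits are deterministic with fan-in two, and may use constants for free. The size of a circuit is its number of gates, and $\size(f)$ is the least size of a circuit for $f$. For a language $L$, we write $L_d$ for its characteristic function on $\bits^d$.

\begin{definition}
Let $\Pi=(\Pi_Y,\Pi_N)$ be a promise problem and let $V(1^n,\alpha,x,w)$ be a randomized verifier. We say that $V$ is \emph{correct at $n$ with advice $\alpha$} if for all $x$ of length at most $n$:
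\begin{itemize}
    \item if $x\in\Pi_Y$, then some $w$ is accepted with probability at least $2/3$;
    \item if $x\in\Pi_N$, then every $w$ is accepted with probability at most $1/3$.
\end{itemize}
We write $\Pi\in\cc{MA}/a(n)$ if some $\poly(n)$-time verifier is correct at every large $n$ with some advice of length at most $a(n)$. The classes $\cc{NP}/a(n)$ and $\cc{NTIME}[T(n)]/a(n)$ are defined in the same way, with deterministic verifiers running in time $\poly(n)$ and $O(T(n))$. The prefix ``i.o.'' requires correctness only at infinitely many $n$.
\end{definition}

A good length $n$ covers all shorter inputs as well. Thus our infinitely-often statements cannot hold merely because some lengths contain no valid instances.

\begin{definition}[Samplable gap]\label{def:gap}
A promise problem $\Pi$ has a \emph{samplable gap} if there are a polynomial $p$ with nonnegative integer coefficients, sets $S_x\subseteq\bits^{p}$ and integers $K_x\ge1$ with the following properties, where $p=p(|x|)\ge 1$.
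\begin{enumerate}
    \item The language $\{(x,y):y\in S_x\}$ is in $\cc{NP}$, and $K_x$ is computable in binary in polynomial time.
    \item If $x\in\Pi_Y$, then $|S_x|\ge K_x$.
    \item If $x\in\Pi_N$, then some circuit $H:\bits^p\to\bits^p$ of size at most $p$ satisfies
    \[ \Pr_{z}[H(z)=y]\ \ge\ \frac{1+1/p}{K_x}\qquad\text{for all } y\in S_x . \]
\end{enumerate}
\end{definition}

The third condition implies $|S_x|<K_x$. All conditions survive an increase of $p$, by padding with zeros. So to verify the definition, it is enough to bound the lengths, the circuit size and the inverse of the gap by separate polynomials.

\begin{fact}\label{fact:hash}
Let $X\subseteq\bits^a$ and $Y\subseteq\bits^b$ satisfy $|X||Y|\ge2^b$. For a uniformly random $\mathbb{F}_2$-affine map $h:\bits^a\to\bits^b$, we have $\Pr[h(X)\cap Y\ne\emptyset]\ge1/2$.
\end{fact}
\begin{proof}
Let $Z$ count the elements of $X$ mapped into $Y$, and let $\mu=\mathbb{E}[Z]\ge1$. Pairwise independence gives $\mathbb{E}[Z^2]\le\mu+\mu^2$. By Cauchy--Schwarz, $\Pr[Z>0]\ge\mu^2/(\mu+\mu^2)\ge1/2$.
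\end{proof}

We use two known theorems.

\begin{theorem}[\cite{LFKN92,BFNW93}]\label{thm:kl}
If $\cc{PSPACE}\subset\cc{P}/\poly$, then $\cc{PSPACE}=\cc{MA}$. If $\cc{EXP}\subset\cc{P}/\poly$, then $\cc{EXP}=\cc{MA}$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 4.3]{TV07}}]\label{thm:tv}
There are a $\cc{PSPACE}$-complete language $L^*$ and an integer $c_0\ge1$ with the following properties.
\begin{enumerate}
    \item (Downward self-reducibility.) $L^*(x)$ is computable in polynomial time with queries to $L^*$ on strings shorter than $x$.
    \item (Self-correction.) Call $g:\bits^d\to\bits$ \emph{close} if it differs from $L^*_d$ on at most a $(d+2)^{-c_0}$ fraction of inputs. A randomized polynomial-time algorithm, given any $x\in\bits^d$ and oracle access to any close $g$, outputs $L^*(x)$ with probability at least $2/3$.
\end{enumerate}
\end{theorem}

\section{Certifying a Non-Image}

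\paragraph{Notation.} Throughout this section, $C:\bits^m\to\bits^{m+1}$ is a circuit of size at most $s$, where $s\ge m\ge1$. We fix a function $f:\bits^d\to\bits$ with $d\ge1$. The vertices of the binary tree of height $d$ are the strings of length at most $d$. The root is the empty string $\lambda$, and the children of $u$ are $u0$ and $u1$.

\subsection{The GGM Tree}

For a string $y$ of length at least $m$, let $\step(y)$ be obtained by replacing the first $m$ bits of $y$ with their image under $C$. This makes the string one bit longer. For $0\le j\le m$ and $y\in\bits^{m+j}$, applying $\step$ exactly $m-j$ times gives a string of length $2m$. We call its two halves $y^{(0)}$ and $y^{(1)}$.

\begin{definition}[The function generated by a string, cf.\ \cite{GGM86,Kor21}]
For $y\in\bits^m$, let $F_y(\lambda)$ be the first bit of $y$. For $m\le|y|\le2m$, a bit $\beta$ and a string $z$, let
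\[ F_y(\beta z):=F_{y^{(\beta)}}(z). \]
\end{definition}

\begin{fact}\label{fact:eval}
$F_y(z)$ is computable in polynomial time from $C$, $y$ and $z$. There is an absolute constant $\kappa$ such that for each $y\in\bits^m$, the restriction of $F_y$ to $\bits^d$ has a circuit of size at most $\kappa dms$.
\end{fact}
\begin{proof}
Each bit of $z$ costs at most $m$ evaluations of $C$ and one selection between two $m$-bit strings.
\end{proof}

\subsection{The Value of a Vertex}

\begin{definition}
Let $u$ be a vertex and $0\le j\le m$, with $j=0$ if $u$ is a leaf. For $y\in\bits^{m+j}$, define
\[ \agr(u,y):=\Pr_{z\in\bits^{d-|u|}}[F_y(z)=f(uz)],\qquad \val(u,j):=\max_{y\in\bits^{m+j}}\agr(u,y). \]
\end{definition}

\begin{lemma}\label{lem:val}
Every leaf $u$ has $\val(u,0)=1$. Every internal vertex $u$ satisfies the following.
\begin{enumerate}
    \item $\val(u,m)=\frac12\bigl(\val(u0,0)+\val(u1,0)\bigr)$.
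    \item If $1\le j\le m$, $y\in\bits^{m+j}$ and $\agr(u,y)>\val(u,j-1)$, then the first $m+1$ bits of $y$ form a non-image of $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
At a leaf, take any $y$ whose first bit is $f(u)$.

For the first item, a string $y$ of length $2m$ has $\agr(u,y)=\frac12(\agr(u0,y^{(0)})+\agr(u1,y^{(1)}))$. Its two halves can be chosen independently.

For the second item, suppose $y=C(v)w$ with $v\in\bits^m$. Then $y=\step(vw)$, so $y$ and $vw$ expand to the same string of length $2m$. Hence $F_y$ and $F_{vw}$ agree on all nonempty inputs. This gives $\agr(u,y)=\agr(u,vw)\le\val(u,j-1)$, a contradiction.
\end{proof}

\subsection{Finding a Jump}

The next lemma supplies the advice in all our proof systems.

\begin{lemma}\label{lem:jump}
Let $D\ge1$ be an integer, and suppose that every circuit of size at most $\kappa dms$ differs from $f$ on at least a $1/D$ fraction of inputs. Let $\eta:=1/(4dmD)$. There are an internal vertex $u$, an index $1\le j\le m$ and an integer multiple $\theta\in[0,1]$ of $\eta$ such that:
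\begin{enumerate}
    \item some $y\in\bits^{m+j}$ has $\agr(u,y)\ge\theta+\eta$;
    \item every $y\in\bits^{m+j}$ whose first $m+1$ bits lie in $\Img(C)$ has $\agr(u,y)\le\theta-\eta$.
\end{enumerate}
The triple $(u,j,\theta)$ can be written with $d+O(\log(2dmD))$ bits.
\end{lemma}
\begin{proof}
By Fact~\ref{fact:eval}, $\val(\lambda,0)\le1-1/D$. Let $u_0=\lambda$, and let $u_{i+1}$ be a child of $u_i$ that minimizes $\val(\cdot,0)$. Lemma~\ref{lem:val} gives $\val(u_i,m)\ge\val(u_{i+1},0)$ and $\val(u_d,0)=1$. Therefore
\[
\sum_{i=0}^{d-1}\sum_{j=1}^{m}\bigl(\val(u_i,j)-\val(u_i,j-1)\bigr)
\ \ge\ \sum_{i=0}^{d-1}\bigl(\val(u_{i+1},0)-\val(u_i,0)\bigr)\ \ge\ \frac1D .
\]
One of the $dm$ terms on the left, say the one for $(u,j)$, is at least $4\eta$.

Let $\theta$ be the least multiple of $\eta$ with $\theta\ge\val(u,j-1)+\eta$. Then $\theta+\eta\le\val(u,j-1)+3\eta\le\val(u,j)$, which proves the first item. The second follows from Lemma~\ref{lem:val}, since $\val(u,j-1)\le\theta-\eta$.
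\end{proof}

\section{Short Proofs with Short Advice}

\subsection{Non-Images as Challenges}

We first give a version of the Goldwasser--Sipser protocol whose bad challenges all lie in the image of one circuit. Merlin chooses the hash functions. A covering argument in the style of Lautemann \cite{Lau83} gives perfect completeness, and the maps $g_i$ below play the role of the encoding of \cite{AGMMM18}.

\begin{lemma}\label{lem:challenge}
Let $\Pi$ have a samplable gap. There are circuits $C_n:\bits^{m}\to\bits^{m+1}$, with $m=m(n)$, constructible in time $\poly(n)$, and a deterministic $\poly(n)$-time predicate $W(1^n,x,r,w)$, such that for all $|x|\le n$ and $r\in\bits^{m+1}$:
\begin{enumerate}
    \item if $x\in\Pi_Y$, then $W$ accepts for some $w$;
    \item if $x\in\Pi_N$ and $W$ accepts for some $w$, then $r\in\Img(C_n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By padding, we may use a single value $p=\poly(n)$, with $p\ge64$, in Definition~\ref{def:gap} for all $|x|\le n$. If $K_x>2^p$, then $x\notin\Pi_Y$, and $W$ rejects. Otherwise set
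\[ k:=p^2,\qquad N:=kp,\qquad J:=N+1,\qquad b:=\lfloor\log K_x^k\rfloor\le N,\qquad T:=S_x^k\subseteq\bits^N . \]
The challenge $r$ consists of blocks $r_1,\dots,r_t\in\bits^N$, where $t=\poly(n)$ is fixed at the end of the proof.

The witness $w$ contains affine maps $h_1,\dots,h_J:\bits^N\to\bits^b$. For each $i\le t$, it also contains an index $j_i$ and an element $y_i\in T$, with certificates that the $k$ components of $y_i$ lie in $S_x$. The predicate $W$ checks the certificates, and checks that $h_{j_i}(y_i)$ equals the first $b$ bits of $r_i$ for every $i$.

\emph{Completeness.} If $x\in\Pi_Y$, then $|T|\ge2^b$. Choose the maps independently at random. By Fact~\ref{fact:hash}, a given $b$-bit string lies outside $\bigcup_j h_j(T)$ with probability at most $2^{-J}$. Since $2^{b-J}<1$, some choice covers $\bits^b$. With these maps, every challenge can be answered.

\emph{Soundness.} Let $x\in\Pi_N$ and suppose that $W$ accepts, so that $T\ne\emptyset$. Let $H^k:\bits^N\to\bits^N$ consist of $k$ independent copies of the sampler $H$. It outputs each $y\in T$ with probability at least
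\[ \frac{(1+1/p)^{k}}{K_x^k}\ \ge\ \frac{2^p}{2^{b+1}}\ =\ 2^{-a},\qquad\text{where } a:=b+1-p . \]
In particular $a\ge0$.

Choose random affine maps $g_1,\dots,g_J:\bits^a\to\bits^N$. The set of preimages of $y\in T$ under $H^k$ has at least $2^{N-a}$ elements. By Fact~\ref{fact:hash}, the images of the $J$ maps all miss this set with probability at most $2^{-J}$. Since $|T|<2^J$, we can fix the maps so that every $y\in T$ has the form $H^k(g_{j'}(v))$.

Now consider the circuit
\[ (j,j',v)\ \longmapsto\ h_j\bigl(H^k(g_{j'}(v))\bigr). \]
Its image contains the first $b$ bits of every $r_i$. It has $a+2\lceil\log J\rceil$ input bits. This is at most $b-1$, because $2\lceil\log(p^3+1)\rceil\le p-2$ for $p\ge64$. Add $N-b$ inputs that are copied to the output, and unused inputs if necessary. The result is a circuit $E:\bits^{N-1}\to\bits^N$ whose image contains $r_1,\dots,r_t$.

The size of $E$ is bounded by a polynomial in $n$ that does not depend on $t$. So $E$ has a description of exactly $q$ bits, for a fixed polynomial $q=q(n)$. Set $t:=q+1$, and define
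\[ C_n(\langle E\rangle,v_1,\dots,v_t):=\bigl(E(v_1),\dots,E(v_t)\bigr), \]
with the all-zero output on invalid descriptions. This circuit has $tN$ outputs and $m=q+t(N-1)=tN-1$ inputs. It depends only on $n$, and its image contains $r$.
\end{proof}

In the next two subsections, $\Pi$ has a samplable gap, and $C_n$ and $W$ are as in Lemma~\ref{lem:challenge}. We fix a polynomial $P$ with $\kappa ms\le P(n)$, where $s\ge m$ bounds the size of $C_n$. For a string $y$, we write $r(y)$ for its first $m+1$ bits.

\subsection{Nondeterministic Proofs}

\begin{lemma}\label{lem:np}
For every $L\in\cc{NE}$ there is a deterministic verifier for $\Pi$ with the following property. Whenever $d\ge1$ and $\size(L_d)>d\cdot P(n)$, it is correct at $n$ with some advice of length $O(d+\log n)$, and with that advice it runs in time $2^{O(d)}\poly(n)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:jump} to $C_n$ and $f=L_d$, with $D=2^d$. The advice consists of $d$, the triple $(u,j,\theta)$, and the number of $d$-bit strings in $L$.

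Merlin lists that many distinct $d$-bit strings, each with a certificate of membership in $L$. By the usual census argument, a valid list determines the truth table of $f$. He also sends $y\in\bits^{m+j}$ and $w$. The verifier computes $\agr(u,y)$ exactly. It accepts if the list is valid, $\agr(u,y)\ge\theta$, and $W(1^n,x,r(y),w)$ accepts.

If $x\in\Pi_Y$, Merlin takes $y$ from the first item of Lemma~\ref{lem:jump}, and $w$ from the first item of Lemma~\ref{lem:challenge}. If $x\in\Pi_N$ and $W$ accepts, then $r(y)\in\Img(C_n)$. So $\agr(u,y)\le\theta-\eta$, and the verifier rejects.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Take $d=\lceil A\log n\rceil$, where the constant $A$ is so large that $2^{\delta d}>d\cdot P(n)$ for all large $n$. Then apply Lemma~\ref{lem:np}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Suppose $\cc{NEXP}\not\subset\cc{P}/\poly$. By padding, some $L\in\cc{NE}$ has no polynomial-size circuits. Fix an integer $A>1/\varepsilon$. For infinitely many $d$ we have $\size(L_d)>d\cdot P(d^A)$. At $n=d^A$, Lemma~\ref{lem:np} gives advice length $O(d)=o(n^{\varepsilon})$ and time $2^{o(n^{\varepsilon})}$.

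For the converse, we first show that the following problem has a samplable gap: given a circuit $G$ on $\ell$ inputs, distinguish acceptance probability at least $2/3$ from at most $1/3$. Let
\[ S:=\{0z:z\in\bits^{\ell}\}\cup\{1z:G(z)=1\},\qquad K:=\lceil\tfrac53\cdot2^{\ell}\rceil . \]
On yes-instances $|S|\ge K$, and on no-instances $|S|\le0.8K$. The sampler draws four uniform $(\ell+1)$-bit strings and outputs the first one that lies in $S$, if any. On a no-instance it outputs each element with probability at least $(15/16)/|S|\ge1.1/K$.

The rest is the argument of \cite{IKW02}. Assume the second statement, and suppose that $\cc{NEXP}\subset\cc{P}/\poly$. Then the language of triples $(M,x,\alpha)$ such that the nondeterministic machine $M$ accepts $(x,\alpha)$ within $2^{|x|}$ steps has polynomial-size circuits. So there is one constant $k$ such that every nondeterministic machine with time $2^{\nu}$ and at most $\nu$ bits of advice has circuits of size $\nu^k$ at all large input lengths $\nu$.

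By diagonalization, some $L\in\cc{EXP}$ has $\size(L_\nu)>\nu^k$ for all large $\nu$ (see \cite{IKW02}). By Theorem~\ref{thm:kl}, $L\in\cc{MA}$. For an input of length $\nu\ge2$ and a given proof, Arthur's test is a circuit $G$ with a description of length at most $\nu^A$, for some constant $A$.

Apply the second statement to the problem above with $\varepsilon=1/(2A)$. For each large good length $n$, let $\nu=\lfloor n^{1/A}\rfloor$. We decide $L_\nu$ by guessing Merlin's proof, and then a proof that $G$ is a yes-instance. This takes time at most $2^{\nu}$. It uses at most $\nu$ bits of advice, including the value of $n$. Hence $\size(L_\nu)\le\nu^k$ infinitely often, a contradiction.
\end{proof}

\subsection{Merlin--Arthur Proofs}

We need the standard test for circuits that claim to compute the language $L^*$ of Theorem~\ref{thm:tv}.

\begin{lemma}\label{lem:test}
There is a randomized polynomial-time test for circuits $Q_0,\dots,Q_d$, where $Q_i$ has $i$ inputs, with the following properties. If every $Q_i$ computes $L^*_i$, it accepts with probability at least $9/10$. If some $Q_i$ is not close, it accepts with probability at most $1/10$.
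\end{lemma}
\begin{proof}
For each $i$, compare $Q_i$ with the downward self-reduction on $3(d+2)^{c_0}$ random inputs, and reject on any mismatch. Answer the queries of the reduction by self-correcting the earlier circuits. Amplify the self-corrector so that, except with probability $1/20$, all calls made to close circuits are answered correctly.

Completeness is immediate. For soundness, consider the first $Q_i$ that is not close. All earlier circuits are close. The sample for $Q_i$ misses its errors with probability at most $e^{-3}<1/20$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ma}]
The language $\{x:|S_x|\ge K_x\}$ is in $\cc{PSPACE}$ and separates $\Pi_Y$ from $\Pi_N$. If $L^*\in\cc{P}/\poly$, it is in $\cc{MA}$ by Theorem~\ref{thm:kl}, and we are done. So assume $L^*\notin\cc{P}/\poly$. We may also assume $\varepsilon\le1$.

\emph{Choosing the hard function.} There is a polynomial $B$ with the following property: if $d\le n$ and some circuit of size at most $d\cdot P(n)$ is close to $L^*_d$, then $\size(L^*_d)\le B(n)$. To see this, amplify the self-corrector to error below $2^{-d}$ and fix its coins.

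Let $d(n)$ be the least $d$ with $\size(L^*_d)>B(n)$. Fix an integer $A>2/\varepsilon$. There are infinitely many $d'$ with $\size(L^*_{d'})>B((d')^A)$. For each of them, $n=(d')^A$ satisfies $d(n)\le d'\le n^{\varepsilon/2}$. We describe a verifier that is correct at every large $n$ of this form.

Write $d=d(n)$ and $f=L^*_d$. By minimality, $L^*_0,\dots,L^*_{d-1}$ have circuits of size $B(n)$. By downward self-reducibility, $f$ has a circuit of size $\poly(n)$. On the other hand, no circuit of size $d\cdot P(n)$ is close to $f$. So Lemma~\ref{lem:jump} applies to $C_n$ and $f$ with $D=(d+2)^{c_0}$, and then $1/\eta\le\poly(n)$. The advice is $(d,u,j,\theta)$. Its length is $d+O(\log n)\le n^{\varepsilon}$.

\emph{The protocol.} Merlin sends circuits $Q_0,\dots,Q_d$ of size $\poly(n)$, a string $y\in\bits^{m+j}$, and $w$. Arthur accepts if the following three checks pass.
\begin{enumerate}
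    \item $W(1^n,x,r(y),w)$ accepts.
    \item The circuits pass the test of Lemma~\ref{lem:test}.
    \item Among $2/\eta^2$ random strings $z\in\bits^{d-|u|}$, at least a $\theta$ fraction satisfy $F_y(z)=f(uz)$. Arthur obtains the values $f(uz)$ by self-correcting $Q_d$, with total error at most $1/20$ when $Q_d$ is close.
\end{enumerate}
This takes time $\poly(n)$. Suppose $Q_d$ is close. By Hoeffding's inequality, the fraction observed in the third check differs from $\agr(u,y)$ by less than $\eta$, except with probability $1/20+2e^{-4}<1/10$.

If $x\in\Pi_Y$, Merlin sends correct circuits, a string $y$ with $\agr(u,y)\ge\theta+\eta$, and a witness $w$ for the challenge $r(y)$. Arthur accepts with probability at least $4/5$.

If $x\in\Pi_N$ and the first check passes, then $r(y)\in\Img(C_n)$, so $\agr(u,y)\le\theta-\eta$. If some $Q_i$ is not close, the second check passes with probability at most $1/10$. Otherwise the third check passes with probability at most $1/10$.
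\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bpp}]
Given $(1^n,\alpha,x)$ and Merlin's message, deciding whether Arthur accepts with probability at least $2/3$ or at most $1/3$ is a $\cc{prBPP}$ problem. Replace Arthur by a deterministic algorithm for it.
\end{proof}

\subsection{Problems with a Samplable Gap}

It remains to prove Theorem~\ref{thm:examples}. The collision problem is immediate. For a circuit $G$ on $\ell$ inputs, take $S=\Img(G)$, $K=2^{\ell}$ and $H=G$. On a no-instance, every element of $S$ has probability at least $2/K$.

\begin{lemma}\label{lem:orbit}
Suppose each input specifies a finite group $\Gamma$ acting on a set $\Omega$, and two points $\omega_0,\omega_1\in\Omega$. Suppose that elements of $\Gamma$ and $\Omega$ have unique encodings of polynomial length. Suppose also that membership in $\Gamma$, the group operations, the action and the order $|\Gamma|$ are computable in polynomial time. Then the language of inputs with $\Gamma\omega_0\ne\Gamma\omega_1$ has a samplable gap.
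\end{lemma}
\begin{proof}
We use the set from the usual public-coin protocol:
\[ S:=\{(\omega,a):\omega\in\Gamma\omega_0\cup\Gamma\omega_1,\ a\in\Gamma,\ a\omega=\omega\},\qquad K:=2|\Gamma| . \]
Membership in $S$ is in $\cc{NP}$. By the orbit--stabilizer theorem, each orbit contributes $|\Gamma|$ pairs. So $|S|=K$ when the orbits differ.

We claim that for every subgroup $A\le\Gamma$, some polynomial-size circuit outputs each element of $A$ with probability at least $0.9/|A|$. This is the random subproduct argument of Erd\H{o}s and R\'enyi \cite{ER65}. Let $U$ be uniform on $A$, let $\mu$ be any distribution on $A$, and let $\mu g$ be its right translate by $g\in A$. The average of $\mu g-U$ over $g$ is zero, so
\[ \mathbb{E}_{g\in A}\,\bigl\|\tfrac12(\mu+\mu g)-U\bigr\|_2^2=\tfrac12\|\mu-U\|_2^2 . \]
Starting from the identity, we can therefore fix $g_1,\dots,g_k\in A$ so that $g_1^{z_1}\cdots g_k^{z_k}$, for uniform $z\in\bits^k$, has squared distance at most $2^{-k}$ from $U$. Taking $k=\lceil2\log(10|A|)\rceil$ proves the claim.

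Suppose now that the orbits coincide, and let $A$ be the stabilizer of $\omega_0$. Sample $g\in\Gamma$ and $a\in A$ independently as in the claim, and output $(g\omega_0,gag^{-1})$. Each element of $S$ arises from exactly $|A|$ pairs $(g,a)$. Its probability is therefore at least $0.81/|\Gamma|=1.62/K$.
\end{proof}

This covers the first item of Theorem~\ref{thm:examples}. A symmetric group acts on adjacency matrices, on multiplication tables, and on linear codes written in reduced row echelon form. A product of three general linear groups acts on $3$-tensors.

For the last item, let $\lambda_1(\Lambda)$ be the Euclidean length of a shortest nonzero vector of the lattice $\Lambda$. We recast the ball-overlap protocol of Goldreich and Goldwasser \cite{GG00} as a counting problem.

\begin{lemma}
Fix $c>0$ and let $\gamma=c\sqrt{\ell/\log\ell}$. The following problem has a samplable gap. Given a basis of a full-rank lattice $\Lambda\subseteq\mathbb{Z}^{\ell}$ with $\gamma\ge1$, and a rational $\rho>0$, accept if $\lambda_1(\Lambda)>\gamma\rho$ and reject if $\lambda_1(\Lambda)\le\rho$.
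\end{lemma}
\begin{proof}
In bounded dimension the problem is solvable in polynomial time, and we take $K=1$ with $S$ a singleton or empty. So assume that $\ell$ is large. Choose an integer $g$ with $\gamma/8\le g\le\gamma/4$. Scale $\Lambda$ and $\rho$ by an integer so that $\rho=\ell^2Q$ for an integer $Q$, and let $R:=g\rho$. Define
\[ X_0:=\{z\in\mathbb{Z}^{\ell}:\|z\|\le g\ell^2\},\qquad X:=Q\cdot X_0+\{0,\dots,Q-1\}^{\ell}. \]
The squared radius of $X_0$ is polynomial in $\ell$. So dynamic programming over the coordinates computes $|X|=Q^{\ell}|X_0|$ in polynomial time, and also computes the element of $X$ with a given index.

Let $\overline X:=X+[0,1)^{\ell}$. Since $Q\sqrt{\ell}\le R/\ell$, this body contains the centered ball of radius $R_-:=R(1-1/\ell)$, and lies in the centered ball of radius $R_+:=R(1+1/\ell)$.

Let $S:=\{e\bmod\Lambda:e\in X\}$, where residues are represented in the fundamental parallelepiped of the basis. Let $K:=|X|$. Membership in $S$ is in $\cc{NP}$. The diameter of $X$ is at most $2R_+\le\gamma\rho$, so $|S|=K$ on yes-instances.

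On a no-instance, fix a nonzero $v\in\Lambda$ with $\|v\|\le\rho$. Since $v$ is an integer vector,
\[ \beta:=\frac{|X\cap(X+v)|}{|X|}=\frac{\vol(\overline X\cap(\overline X+v))}{\vol(\overline X)} . \]
Consider the cylinder of radius $\sqrt{R_-^2-\rho^2}$ whose axis runs from $0$ to $\rho v/\|v\|$. All its points are within distance $R_-$ of both $0$ and $v$, so it lies in the intersection. The unit ball in dimension $\ell$ has at most twice the volume of the unit ball in dimension $\ell-1$. Using $g\rho/2\le R_-\le g\rho$ and $g^2=\Theta(\ell/\log\ell)$, we obtain
\[ \beta\ \ge\ \frac{\rho}{2R_-}\Bigl(1-\frac{\rho^2}{R_-^2}\Bigr)^{(\ell-1)/2}\Bigl(\frac{R_-}{R_+}\Bigr)^{\ell}\ \ge\ \frac1{18g}\Bigl(1-\frac4{g^2}\Bigr)^{\ell/2}\ \ge\ \ell^{-O(1)} . \]

Let $X':=X\setminus(X+v)$. Every residue in $S$ has a representative in $X'$: start in $X$, and subtract $v$ as long as the result stays in $X$. The sampler has $v$ hard-wired and draws $e,e'\in X$ independently. It outputs $e\bmod\Lambda$ if $e\in X'$, and $e'\bmod\Lambda$ otherwise.

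A residue with representative $e^*\in X'$ is output when $e=e^*$. It is also output when $e\notin X'$ and $e'=e^*$. For uniform draws, these disjoint events have total probability $(1+\beta)/K$. To draw from $X$ with fair coins, reduce a random integer of $\lceil\log K\rceil+\ell$ bits modulo $K$ and use it as an index. This loses a factor of at most $(1-2^{-\ell})^2$, which leaves probability at least $(1+\beta/2)/K$.
\end{proof}

\end{document}
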